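\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Lie}{\mathcal{L}}

\title{Steady Ricci solitons from Hopf fibrations as singularity models of closed Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nondegenerate steady Ricci soliton with a regular paraboloidal end of rational exponent models a finite-time singularity of a Ricci flow on a closed manifold. The base of the paraboloid may be an unstable Einstein manifold. Outside a discrete set of parameters, the theorem applies to the paraboloidal solitons of Chi and Wink from the quaternionic and octonionic Hopf fibrations, and to those of Ivey. It also applies to Appleton's solitons over $\mathbb{CP}^m$. On every closed manifold of dimension $4m+4\geq 8$, a continuum of positively curved steady solitons occur as singularity models.
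\end{abstract}

\maketitle

\section{Introduction}

A complete Riemannian manifold $(S,g_S)$ is a \emph{steady gradient Ricci soliton} if
\begin{equation}\label{eq_soliton}
\Ric=\nabla^2f
\end{equation}
for some function $f$. Such a metric moves by diffeomorphisms under the Ricci flow. Our solitons are not Ricci-flat, and we normalize them by $R+|\nabla f|^2=1$. A \emph{singularity model} is a nonflat smooth limit of parabolic rescalings of a Ricci flow on a closed manifold at a finite singular time. Singularity models are non-collapsed \cite{Per}. A main reason for constructing non-collapsed steady solitons is the expectation that they model Type II singularities.

Many such solitons have cohomogeneity one and open up like a paraboloid. The first was found by Bryant \cite{Bry}. Ivey \cite{Ive} and Dancer--Wang \cite{DW} constructed warped product examples, and Appleton \cite{App1} found examples on complex line bundles. Wink \cite{Win} and Chi \cite{Chi} obtained one-parameter families from the quaternionic and octonionic Hopf fibrations, whose paraboloids are based on the Jensen and Bourguignon--Karcher spheres. Some of Chi's solitons have positive sectional curvature.

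Much less is known about which of these solitons the flow produces. Gu--Zhu \cite{GZ} and Angenent--Isenberg--Knopf \cite{AIK} obtained the Bryant soliton from rotationally symmetric flows on spheres. Appleton \cite{App2} obtained the Eguchi--Hanson metric from flows on a noncompact manifold, and he predicted on numerical grounds that his solitons also occur \cite{App1,App2}. For asymptotically conical \emph{shrinking} solitons, Stolarski \cite{Sto} proved a general realization theorem on closed manifolds. We know of no such theorem for steady solitons, and of no earlier realization on a closed manifold of any soliton above other than Bryant's.

This paper proves a realization theorem for steady solitons. Its hypotheses are an expansion at infinity and the vanishing of a kernel. We write $(\Rm*h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Rm*g=\Ric$.

\begin{definition}\label{def_RAP}
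Let $(N^n,g_N)$ be a closed manifold with $\Ric=\frac12g_N$ and nonnegative sectional curvature. Let $\kappa$ be a trace-free, divergence-free symmetric tensor on $N$, possibly zero, with
\[
\Delta\kappa+2\Rm*\kappa=\mu\kappa,\qquad \tfrac12<\mu\leq1 .
\]
A steady soliton is \emph{regularly asymptotically paraboloidal} (RAP) with \emph{exponent} $\mu$ if the complement of a compact set is $(z_0,\infty)\times N$, on which $g_S=e^{2\beta}dz^2+z\gamma_z$ and $\nabla f=\xi\partial_z$, with
\begin{equation}\label{eq_RAP}
(\beta,\gamma_z,\xi)=\Big(\frac{n-4}{4z},\ g_N+z^{-\mu}\kappa,\ 1-\frac{n-2}{2z}\Big)+O(z^{-1-\delta})
\end{equation}
for some $\delta>0$. The error bound is required for all derivatives with respect to $z\partial_z$ and $\nabla^N$. If $\kappa=0$, we take $\mu=1$.
\end{definition}

\begin{definition}
Let $G$ be a compact group, possibly trivial, acting on a RAP soliton. Assume that it preserves $g_S$ and $f$, and acts on the end through isometries of $N$ that preserve $\kappa$. The soliton is \emph{$G$-nondegenerate} if the operator
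\[
L_Sh=\Delta h+\nabla_{\nabla f}h+2\Rm*h
\]
has no kernel on $G$-invariant symmetric $2$-tensors in $L^2(e^fdV)$.
\end{definition}

\begin{definition}\label{def_occurs}
Let $M$ be a closed manifold containing $S$ as an open subset, and put $\lambda(t)=k|t|^{1-1/k}$. The soliton \emph{occurs on $M$ with order $k$} if there is a smooth Ricci flow $g(t)$, $t\in[t_0,0)$, on $M$ with the following properties.
\begin{enumerate}
\item For suitable base points, the flows $\vartheta\mapsto\lambda(t)^{-2}g(t+\lambda(t)^2\vartheta)$ converge smoothly, as $t\to0$, to the Ricci flow generated by $(S,g_S,f)$.
\item $\lambda(t)^2\max_M|\Rm_{g(t)}|\to\max_S|\Rm_{g_S}|$ as $t\to0$.
\item The curvature of $g(t)$ stays bounded on $M\setminus S$.
\end{enumerate}
\end{definition}

The singularity is thus local and of Type II, with curvature of order $|t|^{-2+2/k}$. We prove four theorems.

\begin{theorem}\label{thm_1}
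Let $S$ be a $G$-nondegenerate RAP steady soliton with rational exponent $\mu$. Let $M$ be a closed $G$-manifold containing $S$ as an invariant open subset. Then $S$ occurs on $M$ with every odd order $k\geq3$ for which $2\mu(k-1)$ is an integer.
\end{theorem}

The equivariant double of a large compact piece of $S$ is always a possible $M$.

\begin{theorem}\label{thm_2}
Consider one of the five one-parameter families of asymptotically paraboloidal steady solitons in Table \ref{tab_1}. Outside a discrete subset of the open parameter interval, each member occurs on the listed closed manifold, with every odd order $k\geq3$ for which $2\mu(k-1)$ is an integer.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{l l l l | l}
$S$ & Base $N$ & $\mu$ & $M$ & Soliton\\
\hline\hline
$\mathbb H^{m+1}$ & Jensen $\mathbb S^{4m+3}$ & $\mu_m$ & $\mathbb S^{4m+4}$ & \cite{Chi}\\
$\mathbb{HP}^{m+1}\setminus\{*\}$ & Jensen $\mathbb S^{4m+3}$ & $\mu_m$ & $\mathbb{HP}^{m+1}$ & \cite{Win}\\
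\hline
$\mathbb O^2$ & Bourguignon--Karcher $\mathbb S^{15}$ & $88/133$ & $\mathbb S^{16}$ & \cite{Chi}\\
$\mathbb{OP}^2\setminus\{*\}$ & Bourguignon--Karcher $\mathbb S^{15}$ & $88/133$ & $\mathbb{OP}^2$ & \cite{Win}\\
\hline
$\mathbb R^{n_1+1}\times\mathbb S^{n_2}$ & $\mathbb S^{n_1}\times\mathbb S^{n_2}$ & $1$ & $\mathbb S^{n_1+n_2+1}$ & \cite{Ive,DW}\\
\hline
\end{tabular}
\medskip
\caption{Here $m\geq1$, $n_1,n_2\geq2$, and $\mu_m=\frac{(2m+2)(2m+3)}{4m^2+14m+9}$.}
\label{tab_1}
\end{table}

\begin{theorem}\label{thm_3}
For $m\geq1$ and $e>m+1$, Appleton's non-collapsed soliton on $\mathcal O(-e)\to\mathbb{CP}^m$ occurs on $\mathbb P(\mathcal O\oplus\mathcal O(-e))$ with every odd order $k\geq3$. In dimension four, it occurs on $\mathbb S^2\times\mathbb S^2$ if $e$ is even and on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ if $e$ is odd.
\end{theorem}

For positively curved solitons, no symmetry of $M$ is needed and no parameter is excluded.

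\begin{theorem}\label{thm_4}
A RAP steady soliton with positive sectional curvature and rational exponent occurs on every closed manifold of its dimension. This applies to all the positively curved solitons with non-round base on $\mathbb H^{m+1}$ and $\mathbb O^2$ in \cite[Theorem 1.8]{Chi}. Hence a continuum of pairwise non-homothetic positively curved steady solitons occur on every closed manifold of dimension $4m+4\geq8$.
\end{theorem}

\begin{remark}
The steady solitons of \cite{Chi} with a cigar-paraboloidal end are collapsed, so they are not singularity models. Theorem \ref{thm_2} therefore decides the question for all the non-Einstein steady solitons in \cite{Chi} with non-round base, except for a discrete set in each paraboloidal family. We do not prove that these sets are empty. Our flows are specially prepared, and we make no claim about generic initial data or about the noncompact flows of \cite{App2}.
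\end{remark}

\begin{remark}
The rates $|t|^{-2+2/k}$ and the heat polynomial of degree $k$ that drives the neck come from \cite{AIK}, following \cite{AV} for mean curvature flow. Correcting a glued ansatz through the Ricci--DeTurck equation and a blow-up estimate is a known strategy; see \cite{BK}. The additional difficulty here is that $N$ is unstable when $\kappa\neq0$. The mode $\kappa$ grows as it travels from the neck to the tip, and it must arrive with exactly the amplitude in \eqref{eq_RAP}. We carry it by a second heat polynomial, of degree $2\mu(k-1)$. This explains the arithmetic condition. For example, $k=55$ is admissible on $\mathbb H^2$.
\end{remark}

In Sections \ref{sec_neck} and \ref{sec_approx} we write down an explicit approximate Ricci flow. In Section \ref{sec_exist} we correct it to an exact one and prove Theorem \ref{thm_1}. Section \ref{sec_asymp} verifies \eqref{eq_RAP} for the cohomogeneity one solitons. The last two sections treat nondegeneracy and prove Theorems \ref{thm_2}--\ref{thm_4}.

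\section{Ricci flow equation on a neck}\label{sec_neck}

In Sections \ref{sec_neck}--\ref{sec_exist} we fix $S,G,M,k$ as in Theorem \ref{thm_1}. All tensors are $G$-invariant. We decrease $\delta$ so that $\delta<\mu-\frac12$. Time ranges over $[t_*,0)$, where $|t_*|$ will be decreased finitely many times, and $\tau=-t$.

The \emph{defect} of a family of metrics $g$ and vector fields $X$ is
\[
E(g,X)=\partial_tg+2\Ric(g)-\Lie_Xg .
\]
It depends only on the metrics on the time slices and on the space-time vector field $\partial_t-X$.

Let $g_0=e^{2\alpha}dx^2+u\,g_N$ and $X=-J\partial_x$, where $\alpha,u,J$ are functions of $(x,t)$. Put $\partial_r=e^{-\alpha}\partial_x$. Then $E(g_0,X)=2E_1e^{2\alpha}dx^2+E_2g_N$, where
\begin{equation}\label{eq_E12}
\begin{split}
E_1&=\alpha_t+J\alpha_x+J_x-\frac{nu_{rr}}{2u}+\frac{nu_r^2}{4u^2},\\
E_2&=u_t+Ju_x+1-u_{rr}-\frac{(n-2)u_r^2}{2u}.
\end{split}
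\end{equation}
The variation of $g_N$ in the direction $\kappa$ changes its Ricci endomorphism by $-\frac\mu2\kappa$. Since $\kappa$ is trace-free and divergence-free, the linearization of $E$ at $g_0$ in the direction $a(x,t)u\kappa$ is
\begin{equation}\label{eq_Elin}
\Big[aE_2+u\Big(a_t+Ja_x-a_{rr}-\frac{nu_r}{2u}a_r-\frac\mu ua\Big)\Big]\kappa .
\end{equation}

Let $\Box=\partial_t-\partial_x^2$, and let $P_i=e^{t\partial_x^2}x^i$ be the heat polynomial of degree $i$. Here $x$ has degree $1$ and $t$ has degree $2$. Put
\[
d=(x^2+\tau)^{1/2},\qquad p=P_k,\qquad q=k^2P_{2k-2}.
\]
Then $p_x^2-q=\tau q_1$ for a homogeneous polynomial $q_1$ of degree $2k-4$. Choose a homogeneous polynomial $q_2$ of degree $2k-2$ with $\Box q_2=-q_1$. We define $u$ implicitly by
\begin{equation}\label{eq_u}
u-q\log u=\tau-p+q_2,\qquad u>Zd^{2k-2},
\end{equation}
on a subset of $\{-3x_0\leq x\leq2\tau^{1/k}\}$. The constant $Z$ is large, and $x_0>0$ is then chosen small.

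For $u\geq Zd^{2k-2}$, the left side of \eqref{eq_u} has $u$-derivative in $[\frac12,\frac32]$. So \eqref{eq_u} has a solution, necessarily unique, exactly where
\[
\Theta_0:=\tau-p+q_2-Zd^{2k-2}+q\log(Zd^{2k-2})=\tau-x^k+O(\tau d^{k-2}+d^{2k-2}|\log d|)
\]
is positive. In that case $u-Zd^{2k-2}$ is comparable to $\Theta_0$. Recall that $k$ is odd. For $x\leq\frac12\tau^{1/k}$, the function $\Theta_0$ is comparable to $\tau+|x|^k$. On the remaining interval, $\Theta_0/\tau$ converges in $C^1$ to $1-y^k$, where $y=x/\tau^{1/k}$. Thus $u$ is defined on
\[
\Omega=\{-3x_0\leq x<x_1(t)\},\qquad x_1(t)/\tau^{1/k}\to1 .
\]
It satisfies $u\leq C(\tau+|x|^k)\leq Cd^2$, and it is comparable to $\tau+|x|^k$ for $x\leq\frac12\tau^{1/k}$. In particular $|\log u|\leq C|\log d|$.

Define
\[
\sigma=\frac{d^{2k-2}}u,\qquad\tilde\sigma=\sigma+d^{2k-4}|\log d|,\qquad\theta=\sigma+d^{k-2}|\log d|,\qquad\frac1\ell=\frac1d+\frac{d^{k-1}}u .
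\]
We have $\sigma<1/Z$ and $d^{2k-4}\leq C\sigma$. Therefore, for each $\epsilon>0$,
\begin{equation}\label{eq_small}
\tilde\sigma\leq\theta,\quad\tilde\sigma\leq C_\epsilon\sigma^{1-\epsilon},\quad\theta\leq C_\epsilon\sigma^{\frac12-\epsilon},\quad d^{k-1}/\ell\leq\theta,\quad\sqrt u\leq C\ell .
\end{equation}
We write $F=O_*(B)$ if $|\partial_x^iF|\leq C_iB\ell^{-i}$ for all $i\geq0$.

\begin{proposition}\label{prop_u}
On $\Omega$ we have $u=O_*(u)$, $u-\tau=O_*(d^k)$, and
\[
u_x=-p_x+O_*(d^{k-1}\theta),\qquad u_{xx}=O_*(\theta),\qquad u_t=-1+O_*(\theta),
\]
\[
\Box u=-1-\frac{u_x^2}u+O_*(\sigma\theta).
\]
\end{proposition}

\begin{proof}
Differentiating \eqref{eq_u} gives
\begin{equation}\label{eq_du}
\Big(1-\frac qu\Big)u_x=-p_x+\partial_xq_2+q_x\log u,\qquad\Big(1-\frac qu\Big)u_t=-1-p_t+\partial_tq_2+q_t\log u .
\end{equation}
A homogeneous polynomial of degree $i$ is $O_*(d^i)$, and $d^{k-1}\leq u/\ell$. Induction on the number of derivatives in the first identity gives $u_x=O_*(d^{k-1})$ and $u=O_*(u)$. All claims but the last now follow from \eqref{eq_u}, \eqref{eq_small} and \eqref{eq_du}.

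Since $\Box p=\Box q=0$, applying $\Box$ to \eqref{eq_u} gives
\[
\Big(1-\frac qu\Big)\Box u=-1-q_1+\frac{qu_x^2}{u^2}-\frac{2q_xu_x}u=-1-q_1+O_*(\sigma\theta).
\]
Both $q_1$ and $q/u$ are $O_*(\sigma)$, so $\Box u=-1-(q+uq_1)/u+O_*(\sigma\theta)$. Finally,
\[
q+uq_1=p_x^2+(u-\tau)q_1=u_x^2+O_*(d^{2k-2}\theta).\qedhere
\]
\end{proof}

Write $p_x^2=\sum_{i=0}^{k-1}c_ix^{2k-2-2i}\tau^i$, so that $c_0=k^2$. Put $j=2\mu(k-1)$ and
\begin{gather*}
\alpha=\frac n4\Big(\frac{c_0x^{2k-2}}u-c_1x^{2k-4}\log u-\sum_{i\geq2}\frac{c_i}{i-1}x^{2k-2-2i}u^{i-1}\Big),\\
J=\frac{nu_x}{2u},\qquad a=k^{2\mu}P_j\,u^{-\mu}.
\end{gather*}
Then $\alpha=O_*(\tilde\sigma)$ and $a=O_*(\sigma^\mu)$. We take $Z$ so large that $|a\kappa|\leq\frac12$, and set
\[
g_\out=e^{2\alpha}dx^2+u(g_N+a\kappa),\qquad X_\out=-J\partial_x .
\]
By Proposition \ref{prop_u}, this metric satisfies $|\nabla^i\Rm|\leq C_iu^{-1-i/2}$. In orthonormal frames, $u\Rm$ differs from the curvature of $\mathbb R\times N$ by $O(\theta+\sigma^\mu)$.

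\begin{lemma}\label{lem_outer}
On $\Omega\times N$ we have $|\nabla^iE(g_\out,X_\out)|\leq C_i\,\sigma^{1+\delta}u^{-1-i/2}$ for all $i\geq0$.
\end{lemma}

\begin{proof}
Proposition \ref{prop_u} gives
\[
\alpha_t=-\frac{nu_t}{4u^2}\sum_ic_ix^{2k-2-2i}u^i=\frac{nu_x^2}{4u^2}+O_*\Big(\frac{\sigma\theta}u\Big).
\]
The terms $u_{rr}-u_{xx}$, $(u_r^2-u_x^2)/u$ and $uJ\alpha_x$ are $O_*(\tilde\sigma\theta)$. Moreover $J_x=\frac{nu_{xx}}{2u}-\frac{nu_x^2}{2u^2}$. Substituting in \eqref{eq_E12}, we find
\[
uE_1=\Big(\frac n4-\frac n2+\frac n4\Big)\frac{u_x^2}u+O_*(\tilde\sigma\theta),\qquad E_2=\Big(-1+\frac n2-\frac{n-2}2\Big)\frac{u_x^2}u+O_*(\tilde\sigma\theta).
\]
Both leading coefficients vanish.

Next, $\Box P_j=0$ and $\Box u^{-\mu}=\mu u^{-\mu-1}(1+O_*(\sigma))$. Hence $u\Box a=\mu a+O_*(\sigma^\mu\theta)$. The terms $uJa_x$, $u_ra_r$ and $u(a_{rr}-a_{xx})$ are also $O_*(\sigma^\mu\theta)$, and therefore so is the bracket in \eqref{eq_Elin}. The terms of $E$ that are at least quadratic in $a$ are $O_*(\sigma^{2\mu}/u)$.

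By \eqref{eq_small} and $\delta<\mu-\frac12\leq\frac12$, each of $\tilde\sigma\theta$, $\sigma^\mu\theta$ and $\sigma^{2\mu}$ is at most $C\sigma^{1+\delta}$. Each covariant derivative costs at most a factor $Cu^{-1/2}$.
\end{proof}

We next compare the neck with the soliton. Put
\[
\lambda=k\tau^{1-1/k},\qquad\rho=|\log\tau|,\qquad z=u/\lambda^2 .
\]
On $[\frac12\tau^{1/k},x_1(t))$ the function $z$ decreases in $x$, and its range contains $[Z,4\rho]$. So $z$ is a coordinate there. A triple $T=(\beta,\gamma,\xi)$ will stand for the pair
\begin{equation}\label{eq_triple}
g=\lambda^2(e^{2\beta}dz^2+z\gamma),\qquad X=\lambda^{-2}\xi\partial_z
\end{equation}
in the space-time coordinates $(z,t)$. Let $T_S$ be the time-independent triple of the soliton.

\begin{proposition}\label{prop_match}
For $\rho/2\leq z\leq4\rho$, the pair $(g_\out,X_\out)$ is represented by a triple $T_\out$ with $T_\out-T_S=O(z^{-1-\delta})$. Moreover $d/\tau^{1/k}=1+O(\tau^{1/4})$. Both bounds hold for all derivatives with respect to $z\partial_z$, $\tau\partial_t$ and $\nabla^N$.
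\end{proposition}

\begin{proof}
Put $\eta=\tau^{1-2/k}\leq\tau^{1/3}$ and $y=x/\tau^{1/k}$. Dividing \eqref{eq_u} by $\tau$ gives
\[
p(y,-\eta)=1-k^2\eta z+\eta\,q_2(y,-\eta)+\eta\log(\lambda^2z)\,q(y,-\eta).
\]
By the implicit function theorem, $y$ is a smooth function of $(\eta,\eta z,\eta\log(\lambda^2z))$, equal to $1$ at the origin. These three quantities and their derivatives are $O(\tau^{1/4})$. By \eqref{eq_du} and the definitions, up to errors $O(\tau^{1/4})$,
\[
\frac{u_x}\lambda=u_t=-\Big(1-\frac1z\Big)^{-1},\qquad\alpha=\frac n{4z},\qquad a=z^{-\mu},\qquad\frac d{\tau^{1/k}}=1 .
\]
The value of $a$ uses $j/k=2\mu(1-1/k)$.

Now $e^{\beta}=e^\alpha\lambda/|u_x|$ and $\xi=-\lambda^2(\partial_t+J\partial_x)z=-u_t-Ju_x+2\lambda\dot\lambda z$, where $\lambda\dot\lambda=O(\eta)$. Up to $O(\tau^{1/4})$ we obtain
\[
\beta=\frac n{4z}+\log\Big(1-\frac1z\Big),\qquad\gamma=g_N+z^{-\mu}\kappa,\qquad\xi=\Big(1-\frac1z\Big)^{-1}-\frac n{2z}\Big(1-\frac1z\Big)^{-2}.
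\]
This agrees with the leading terms of \eqref{eq_RAP} up to $O(z^{-2})$, and $\tau^{1/4}$ is smaller than every power of $1/\rho$.
\end{proof}

\section{Approximate Ricci flows on closed manifolds}\label{sec_approx}

We close up the neck at both ends. Let $\chi$ be a smooth cutoff with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Extend $z$ from the far part of the end to a positive smooth function on $S$.

At the right end, attach the cap $\{z<3\rho\}\subset S$ to the part $\{z>\rho/2\}$ of $\Omega\times N$, using the coordinate $z$. On $\{z\leq\rho\}$ use the pair $(\lambda^2g_S,\lambda^{-2}\nabla f)$. On the overlap use the triple
\[
T_S+\chi(z/\rho)(T_\out-T_S).
\]
Put $u=\lambda^2z$ on the cap. Put $d=\tau^{1/k}$ on $\{z\leq\rho\}$, and interpolate with $(x^2+\tau)^{1/2}$ by the same cutoff.

At the left end, fix a large $z_1$ and let $M'=M\setminus\{z\leq z_1\}$. Identify the collar $(z_1,z_1+1]\times N$ of $M'$ with $[-3x_0,0)\times N$. For $x<0$, the functions $u,\alpha,a,J$ are smooth up to $t=0$. Extend $g_\out,X_\out,u,d$ from $\{-2x_0\leq x<0\}$ smoothly to $M'\times[t_*,0]$, with $u>0$ and $x_0\leq d\leq\frac14$ on the added part. Let $E_0$ be the defect on $M'$ at $t=0$. Replace $g_\out$ by
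\[
g_\out-t\chi_1E_0,\qquad\chi_1=\chi(-\rho x),
\]
where $\chi_1=1$ on the added part.

The result is a space-time whose slices are equivariantly diffeomorphic to $M$. It carries metrics $\hat g(t)$ and a vector field $\partial_t-X$. The flow of this vector field identifies the space-time with $M\times[t_*,0)$. In this identification,
\[
\partial_t\hat g=-2\Ric(\hat g)+\hat E,
\]
where $\hat E$ is the defect. Unless we work in the coordinates of the cap or the neck, $\partial_t$ now refers to this identification.

The functions $u$, $d$, $z=u/\lambda^2$ and $\sigma=d^{2k-2}/u$ are defined on all of $M$. On $\{z\leq3\rho\}$ we have $k^2z\sigma=1+O(\tau^{1/4})$. On the neck,
\begin{equation}\label{eq_sigma}
\sigma\leq C/z\quad\text{if }x\geq-\tau^{1/k},\qquad\sigma\leq C|x|^{k-2}\quad\text{if }x\leq-\tau^{1/k}.
\end{equation}

On the cylinder $(\mathbb R\times N,dy^2+g_N)$, the operator
\[
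\Delta-\tfrac y2\nabla_{\partial_y}+2\Rm*
\]
is self-adjoint in $L^2(e^{-y^2/4}dV)$, with discrete spectrum bounded above. We can therefore fix $A\in(1,1+\delta)$ such that
\[
L_C=\Delta-\tfrac y2\nabla_{\partial_y}+2\Rm*{}+(k-2)A
\]
is invertible. Put $\nu=\frac12(1+\delta-A)$.

\begin{proposition}\label{prop_error}
On $M\times[t_*,0)$ we have $|\nabla^i\hat E|\leq C_i\,\rho^{-2\nu}\sigma^Au^{-1-i/2}$ for all $i\geq0$.
\end{proposition}

\begin{proof}
On $\{z\leq\rho\}$, equation \eqref{eq_soliton} gives $\hat E=2\lambda\dot\lambda g_S$. Thus $u|\hat E|\leq C\tau^{1/3}\rho$ and $\nabla\hat E=0$, while $\sigma\geq c/\rho$.

On $\{\rho\leq z\leq2\rho\}$, compare $\hat E$ with $\chi E(T_\out)+(1-\chi)E(T_S)$. Each term of the difference either contains a derivative of $\chi(z/\rho)$ and a factor $T_\out-T_S$, or is at least quadratic in $T_\out-T_S$. Here the factors may be differentiated. The $z$-derivatives of $\chi(z/\rho)$ are $O(1/z)$, and $\lambda^2\partial_t\chi(z/\rho)=O(\tau^{1/3})$. By Proposition \ref{prop_match}, the difference has norm $O(\lambda^{-2}z^{-2-\delta})=O(\sigma^{1+\delta}/u)$, and each derivative costs $Cu^{-1/2}$. Lemma \ref{lem_outer} and $\sigma\leq C/\rho$ now give the claim.

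On $\{z\geq2\rho,\ x\geq-1/\rho\}$, the claim follows from Lemma \ref{lem_outer}, since $\sigma\leq C/\rho$ by \eqref{eq_sigma}.

On the rest of $M$ we have $d\geq1/\rho$. There each space-time derivative of $g_\out$, $g_\out^{-1}$ and $X_\out$ is bounded by a power of $\rho$, on the whole time interval from $t$ to $0$. Hence, in the original coordinates,
\[
\hat E=(1-\chi_1-t\partial_t\chi_1)E_0+O(\tau\rho^C),
\]
and likewise for derivatives. The first term is supported in $\{x\geq-2/\rho\}$, where Lemma \ref{lem_outer} and \eqref{eq_sigma} apply. The second is smaller than every power of $1/\rho$, while $\sigma\geq c\rho^{2-2k}$.
\end{proof}

Define the weight
\[
w=e^{Kt}|\log d|^{-\nu}\sigma^A,
\]
where $K\geq0$ is chosen below. Let $\Lambda$ be the sum of $|\hat E|$ and the largest eigenvalue of $h\mapsto2\Rm*h$. We call $\{z\leq R\}$ the \emph{tip core} and $\{|x|\leq R\sqrt\tau\}$ the \emph{neck core}.

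\begin{lemma}\label{lem_weight}
There are $K,R,c>0$ such that, for small $|t_*|$, the inequality
\begin{equation}\label{eq_super}
(\partial_t-\Delta)w\geq(\Lambda+c/u)w
\end{equation}
holds outside the two cores. Moreover, on all of $M\times[t_*,0)$,
\begin{gather}
\mathrm{inj}\geq c\sqrt u,\qquad|\nabla^i\Rm|\leq C_iu^{-1-i/2},\qquad|\nabla^i\hat E|\leq C_i\rho^{-\nu}w\,u^{-1-i/2},\label{eq_geom1}\\
u^{-1/2}|\nabla u|+|\partial_tu|+u^{1/2}|\nabla\log w|+u|\partial_t\log w|\leq C,\qquad w\leq C|\log d|^{-\nu}.\label{eq_geom2}
\end{gather}
\end{lemma}

\begin{proof}
Let $h$ be a symmetric tensor on $\mathbb R\times N$, with eigenvalues $h_i$. The sectional curvatures $K_{il}$ of its eigenplanes are nonnegative, so
\begin{equation}\label{eq_cyl}
2\langle\Rm*h,h\rangle=2\sum_{i\neq l}K_{il}h_ih_l\leq2\sum_i\Ric_{ii}h_i^2\leq|h|^2 .
\end{equation}

First consider $R\leq z\leq2\rho$. By \eqref{eq_RAP}, \eqref{eq_cyl} and Propositions \ref{prop_match} and \ref{prop_error}, we have $u\Lambda\leq1+Cz^{-1/2}+C\rho^{-2\nu}$. Up to a factor $1+O(\tau^{1/4})$, the weight is $z^{-A}$ times a function of $t$ whose logarithmic derivative is $O(1/\tau)$. Since $\partial_tz=-\lambda^{-2}\xi$, we get
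\[
uw^{-1}(\partial_t-\Delta)w=A+O(1/z)+O(\tau^{1/5}).
\]
As $A>1$, inequality \eqref{eq_super} holds here for large $R$.

Next consider $z\geq2\rho$ and $d\leq d_1$, where $d_1<x_0$ is small. The correction $t\chi_1E_0$ changes the quantities below by $O(\tau\rho^C)$ only. A function $F$ of $(x,t)$ satisfies $|\Delta F|\leq C(|F_{xx}|+|F_x|/\ell)$. Proposition \ref{prop_u} gives
\[
u\,\partial_t\log u=-1+O(\theta),\qquad u|\Delta\log u|+u|\nabla\log u|^2=O(\theta).
\]
For $F=\log d$ and $F=\log|\log d|$, we have $u(|\partial_tF|+|\Delta F|+|\nabla F|^2)\leq C(\theta+u/d^2)$. Therefore
\[
uw^{-1}(\partial_t-\Delta)w-u\Lambda\geq A-1-C(\theta+\sigma^\mu+u/d^2+\rho^{-2\nu}).
\]
Outside the neck core, $u/d^2\leq C(R^{-2}+d_1^{k-2})$. By \eqref{eq_sigma}, $\sigma\leq C(\rho^{-1}+d_1^{k-2})$. So \eqref{eq_super} holds here if $d_1$ is small and $R$ is large, for every $K\geq0$.

On $\{d\geq d_1\}$ all the data are uniformly smooth up to $t=0$, and \eqref{eq_super} holds for large $K$.

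The bound on $\hat E$ follows from Proposition \ref{prop_error}, because $d\geq\sqrt\tau$ implies $w\geq c\rho^{-\nu}\sigma^A$. The remaining bounds follow from the formulas above on the neck, from \eqref{eq_RAP} on the cap, and from compactness on $\{d\geq d_1\}$.
\end{proof}

\section{Existence of singular Ricci flows}\label{sec_exist}

We now correct $\hat g$ to an exact solution. The linearized operator is $\mathcal P=\partial_t-\Delta_L$, where
\[
\Delta_Lh=\Delta h+2\Rm*h-\Ric\circ h-h\circ\Ric .
\]
Lemma \ref{lem_weight} controls $\mathcal P$ outside the cores. Inside the cores it is modeled on $L_S$ and $L_C$, which we study first.

\begin{proposition}\label{prop_decay}
Let $H$ solve $\partial_\vartheta H=L_SH$ on $S\times I$, with $|H|\leq Cz^{-A}$. Suppose that the interval $I$ is unbounded below, or that $H$ has compact support at its left endpoint. Then $|H|\leq C'e^{-3f/4}$. The same bound holds for every $h\in L^2(e^fdV)$ with $L_Sh=0$, and for its derivatives.
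\end{proposition}

\begin{proof}
Let $\Lambda_S$ be the largest eigenvalue of $2\Rm*$ on $S$, and let $\mathcal H=\Delta+\nabla_{\nabla f}+\Lambda_S$ act on functions. Then $(\partial_\vartheta-\mathcal H)|H|\leq0$ where $H\neq0$. By \eqref{eq_cyl}, $\Lambda_S\leq(1+o(1))/z$. Also $\Delta f+|\nabla f|^2=1$ and $|\nabla f|\to1$. Fix $B\in(1,A)$. For $z\geq R_1$, with $R_1$ large, we get
\[
\mathcal He^{-3f/4}\leq0,\qquad\mathcal Hz^{-B}\leq-cz^{-B-1}.
\]

Choose $C'$ so that $|H|\leq C'e^{-3f/4}$ on $\{z\leq R_1\}$, and at the left endpoint of $I$ if there is one. Given $\epsilon>0$, choose $R_2$ so that $|H|\leq\epsilon z^{-B}$ for $z\geq R_2$. On $\{R_1\leq z\leq R_2\}$, the maximum principle gives
\[
|H|\leq C'e^{-3f/4}+\big(\epsilon+Ce^{-c(\vartheta-\vartheta_0)/R_2}\big)z^{-B}\qquad(\vartheta\geq\vartheta_0).
\]
If $I$ has a left endpoint, take it as $\vartheta_0$; the term with the exponential in $\vartheta$ is then not needed. Otherwise let $\vartheta_0\to-\infty$. In both cases, let $\epsilon\to0$.

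If $L_Sh=0$ and $h\in L^2(e^fdV)$, local elliptic estimates give $|h|\leq Ce^{-f/2}$. Since $f/z\to1$, the first part applies. Elliptic estimates then bound the derivatives.
\end{proof}

Conjugation by $e^{f/2}$ turns $L_S$ into $\Delta-\frac14|\nabla f|^2-\frac12\Delta f+2\Rm*$, whose potential tends to $-\frac14$. Hence $L_S$ is self-adjoint and bounded above, and its spectrum in $(-\frac14,\infty)$ is discrete. By nondegeneracy, it is invertible on invariant tensors.

For $\bullet\in\{S,C\}$, let $U_\bullet$ be the sum of the eigenspaces of $L_\bullet$ with positive eigenvalue. This space is finite-dimensional. By approximating a basis, choose a space $V_\bullet$ of smooth compactly supported invariant tensors whose orthogonal projection onto $U_\bullet$ is an isomorphism. Then
\begin{equation}\label{eq_transv}
V_\bullet\cap U_\bullet^\perp=0=U_\bullet\cap V_\bullet^\perp .
\end{equation}

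\begin{proposition}\label{prop_liouville}
Let $H$ be an invariant solution of $\partial_\vartheta H=L_\bullet H$ on a closed unbounded interval $I$. Assume that $|H|\leq Cz^{-A}$ if $\bullet=S$, and that $|H|\leq C(1+y^2)^{(k-1)A}$ if $\bullet=C$. Assume that $H\in V_\bullet$ at a left endpoint of $I$, and that $H\perp V_\bullet$ at a right endpoint. Then $H=0$.
\end{proposition}

\begin{proof}
The tensor $H(\vartheta)$ is bounded in the weighted $L^2$ space. For $\bullet=S$ this follows from Proposition \ref{prop_decay}. By the usual energy estimate with cutoffs, $H$ evolves by the semigroup of $L_\bullet$. Since $0$ is not in the spectrum, boundedness forces $H\in U_\bullet^\perp$ if $I$ is unbounded above, and $H\in U_\bullet$ if $I$ is unbounded below. Now apply \eqref{eq_transv}.
\end{proof}

Enlarge $R$ so that the supports of $V_S$ and $V_C$ lie in $\{z\leq R\}$ and $\{|y|\leq R\}$. At time $t$, we transplant $V_S$ to the cap. We transplant $V_C$ to the neck by the map $\Psi_t$ given by $y=x/\sqrt\tau$. The two images have disjoint supports, and we denote their sum by $V(t)$. For a tensor $h$ on $M$, we write $h\perp V(t)$ if its restrictions to the cap and the neck, moved to $S$ and $\mathbb R\times N$, are orthogonal to $V_S$ and $V_C$. This imposes $\dim V(t)$ linear conditions.

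For $i\in\{0,2\}$, define
\[
\|h\|_i=\sup_{(o,t)}\ w(o,t)^{-1}\big|u(o,t)^{-1}h(t)\big|_{C^{i,1/2}},
\]
where the spatial H\"older norm is taken on the ball of a small fixed radius about $o$ in the metric $u(o,t)^{-1}\hat g(t)$. We work with tensors whose spatial derivatives of order at most $i$ are continuous in space and time.

By \eqref{eq_geom1} and \eqref{eq_geom2}, the rescaled metrics have uniformly bounded geometry on parabolic neighborhoods of a fixed size. The functions $u$ and $w$ vary there by bounded factors. Parabolic Schauder estimates require only spatial H\"older continuity of the data \cite{Kne,Lor}. As $\mathcal P$ has scalar principal part, they give on each interval $[t_0,t_1]\subset[t_*,0)$
\begin{equation}\label{eq_schauder}
\|h\|_2\leq C\big(\sup|h|/w+\|u\mathcal Ph\|_0+\|h(t_0)\|_2\big),
\end{equation}
with $C$ independent of $t_0$ and $t_1$.

\begin{lemma}\label{lem_linear}
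There are $C$ and $t_*$ such that the following holds whenever $t_*\leq t_0$ and $-t_0^2\leq t_1<0$. For each invariant $F$ on $M\times[t_0,t_1]$ with $\|uF\|_0<\infty$, there is a unique invariant $h$ with
\[
\mathcal Ph=F,\qquad h(t_0)\in V(t_0),\qquad h(t_1)\perp V(t_1).
\]
It satisfies $\|h\|_2\leq C\|uF\|_0$.
\end{lemma}

\begin{proof}
It suffices to prove the estimate. Indeed, the final conditions are $\dim V(t_0)$ affine equations for $h(t_0)$, and the estimate shows that their linear part is injective.

Norms on $V_S$ and $V_C$ are equivalent, so $\|h(t_0)\|_2\leq C\sup|h|/w$. By \eqref{eq_schauder}, it remains to bound $\sup|h|/w$. If this is impossible, there are solutions $h_i$ on intervals $[t_{0,i},t_{1,i}]$ with
\[
t_{0,i}\to0,\qquad\max|h_i|/w=1,\qquad\|uF_i\|_0\to0 .
\]
The norms $\|h_i\|_2$ are then bounded. Let the maximum be attained at $(o_i,t_i)$.

We claim that $(o_i,t_i)$ lies in a core for large $i$. If $t_i=t_{0,i}$, this follows from the support of $V(t_{0,i})$. Otherwise, the Ricci terms in $\Delta_L$ cancel those from $\partial_t\hat g$, and
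\[
(\partial_t-\Delta)|h_i|\leq\Lambda|h_i|+|F_i|
\]
at $(o_i,t_i)$. At this point $(\partial_t-\Delta)(|h_i|-w)\geq0$. Outside the cores, \eqref{eq_super} would give $c\leq\|uF_i\|_0$. This proves the claim.

Suppose that a subsequence lies in the tip core. In the coordinates of the cap, put
\[
H_i(\vartheta)=\rho(t_i)^\nu\lambda(t_i)^{-2}h_i\big(t_i+\lambda(t_i)^2\vartheta\big).
\]
Since $\lambda^2/\tau\to0$, the ratios $\lambda(t)/\lambda(t_i)$ and $\rho(t)/\rho(t_i)$ tend to $1$ for bounded $\vartheta$. The rescaled metrics converge to $g_S$, and $\rho(t_i)^\nu w$ converges to a positive multiple of $z^{-A}$. The $H_i$ are locally bounded in $C^{2,1/2}$ in space and are locally uniformly Lipschitz in time. A subsequence therefore converges to a nonzero solution of
\[
\partial_\vartheta H=\Delta_LH+\Lie_{\nabla f}H=L_SH,\qquad|H|\leq Cz^{-A}.
\]
The rescaled intervals have length at least $|t_{0,i}|/(2\lambda(t_{0,i})^2)\to\infty$. The conditions at a finite endpoint pass to the limit, because $V_S$ is finite-dimensional and compactly supported. This contradicts Proposition \ref{prop_liouville}.

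Suppose that a subsequence lies in the neck core. In the coordinates of the neck, define $H_i$ by
\[
h_i(t)=\rho(t_i)^{-\nu}\tau^{1+(k-2)A}\,\Psi_t^*H_i(\vartheta),\qquad\tau=|t_i|e^{-\vartheta}.
\]
For bounded $y$, we have $u/\tau\to1$ and $\alpha,a,\sqrt\tau J\to0$, together with all rescaled spatial derivatives. Moreover,
\[
\rho(t_i)^\nu\tau^{-(k-2)A}w\to2^\nu(1+y^2)^{(k-1)A}.
\]
On $dx^2+\tau g_N$, this substitution turns $\mathcal Ph=0$ into $\partial_\vartheta H=L_CH$. The rescaled intervals have length at least $|\log|t_{0,i}||\to\infty$. A subsequence again converges to a nonzero solution that contradicts Proposition \ref{prop_liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_1}]
For $g=\hat g+h$, let $W^l=g^{ij}(\Gamma^l_{ij}-\hat\Gamma^l_{ij})$. The Ricci--DeTurck equation $\partial_tg=-2\Ric(g)+\Lie_Wg$ reads
\begin{equation}\label{eq_deturck}
\mathcal Ph=-\hat E+\mathcal Q(h).
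\end{equation}
Here $\mathcal Q(h)$ is a sum of contractions of $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients that are smooth in $h$ for $|h|<1$. Since $w$ is bounded, for small $\|h\|_2$ and $\|h'\|_2$ we have
\[
\|u(\mathcal Q(h)-\mathcal Q(h'))\|_0\leq C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .
\]
By \eqref{eq_geom1}, $\|u\hat E\|_0\leq C\rho(t_0)^{-\nu}$ on $[t_0,0)$.

Fix $t_0$ close to $0$. For each $t_1\in[-t_0^2,0)$, Lemma \ref{lem_linear} and the contraction principle give a solution of \eqref{eq_deturck} on $[t_0,t_1]$ with $\|h\|_2\leq C\rho(t_0)^{-\nu}$. The constant does not depend on $t_1$. Letting $t_1\to0$ along a subsequence, we obtain a solution on $[t_0,0)$ with the same bound. It is smooth by parabolic regularity. Interior estimates and \eqref{eq_geom1} give
\[
u^{i/2}|\nabla^ih|\leq C_iw\leq C_i'|\log d|^{-\nu}\qquad(t\geq t_0/2).
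\]
Pulling $g$ back by the flow of $-W$ gives a Ricci flow on $M\times[t_0,0)$.

On the cap, $|\log d|\to\infty$ as $t\to0$. In the coordinates of the cap, it follows that $\lambda^{-2}g\to g_S$ and $\lambda^2(X+W)\to\nabla f$ smoothly on compact subsets of $S$. This proves part (1) of Definition \ref{def_occurs}. On all of $M$ we have $|\Rm_g|\leq C/u=C\lambda^{-2}/z$, which gives part (2).

Finally, on $\{d\geq x_0\}$ the curvature and the vector field $X+W$ are bounded independently of $t_0$. We identify the initial slice with $M$ by the identity on $M\setminus S$. If $|t_0|$ is small, points of $M\setminus S$ do not reach $\{x\geq-2x_0\}$ before time $0$. This proves part (3).
\end{proof}

\section{Asymptotics}\label{sec_asymp}

We now turn to the solitons in Theorems \ref{thm_2} and \ref{thm_3}. They have the form
\[
g_S=dr^2+e^{2y_1(r)}g_1+e^{2y_2(r)}g_2,\qquad f=f(r),
\]
where $g_1$ and $g_2$ live on summands of dimensions $n_1$ and $n_2$, with $n=n_1+n_2$. The Ricci eigenvalues of an orbit are
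\[
R_1=(n_1-1)e^{-2y_1}+B_1e^{2y_1-4y_2},\qquad R_2=B_2e^{-2y_2}-B_3e^{2y_1-4y_2}.
\]
The constants are listed in Table \ref{tab_2}. In the complex case, $G$ includes complex conjugation. In each case the orbit has no nonzero invariant one-form, and invariant symmetric $2$-tensors are diagonal with respect to $dr^2,g_1,g_2$.

\begin{table}[ht]
\centering
\begin{tabular}{l l l l l}
Case & $G$ & $(n_1,n_2,B_1,B_2,B_3)$ & $\omega_*$ & $\mu$\\
\hline\hline
quaternionic & $Sp(m+1)Sp(1)$ & $(3,4m,4m,4m+8,6)$ & $\frac1{2m+3}$ & $\mu_m$\\[2pt]
octonionic & $\mathrm{Spin}(9)$ & $(7,8,8,28,14)$ & $\frac3{11}$ & $\frac{88}{133}$\\[2pt]
product & $O(n_1+1)\times O(n_2+1)$ & $(n_1,n_2,0,n_2-1,0)$ & $\frac{n_1-1}{n_2-1}$ & $1$\\[2pt]
complex & $U(m+1)\rtimes\mathbb Z_2$ & $(1,2m,2m,2m+2,2)$ & $1$ & $-\frac{m+1}m$\\[2pt]
\hline
\end{tabular}
\medskip
\caption{}\label{tab_2}
\end{table}

Put $\Phi=n_1y_1+n_2y_2+f$ and $R_s=n_1R_1+n_2R_2$. The normalized soliton equations are
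\begin{equation}\label{eq_ode}
y_i''+\Phi'y_i'=R_i,\qquad\Phi''=-n_1y_1'^2-n_2y_2'^2,\qquad\Phi''+\Phi'^2=1+R_s .
\end{equation}
We use the following known facts.
\begin{enumerate}
\item[(F1)] The solitons are complete, and $e^{2y_1-2y_2}\to\omega_*$ as $r\to\infty$. Except in the product case, $y_1\leq y_2$. See \cite[Theorems 1.3--1.5, Sections 3 and 5]{Chi} and \cite{Win} for the first two cases, \cite{DW} for the third, and \cite[Theorems 1.3 and 6.1]{App1} for the fourth.
\item[(F2)] For $r>0$ we have $0<f'\leq1$ and $0<n_1y_1'+n_2y_2'\leq n/r$; see \cite[Propositions 2.3 and 2.4]{BDW}.
\end{enumerate}

Let $g_N$ be the Einstein metric with ratio $\omega_*$ and $\Ric=\frac12g_N$. It has nonnegative sectional curvature; for the Jensen and Bourguignon--Karcher metrics see \cite{VZ}. Define $z$ and $\varphi$ by writing the orbit metric as
\[
z\big(e^{2n_2\varphi/n}g_N|_1+e^{-2n_1\varphi/n}g_N|_2\big).
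\]
Then $\varphi=y_1-y_2-\frac12\log\omega_*$, and
\[
zR_s=\Sigma(\varphi)=\tfrac n2+O(\varphi^2),\qquad z(R_1-R_2)=\Theta(\varphi)=-\mu\varphi+O(\varphi^2),
\]
with $\mu$ as in Table \ref{tab_2}. For example, in the quaternionic case, with $\omega=e^{2y_1-2y_2}$,
\[
e^{2y_2}(R_1-R_2)=\frac{2(1-\omega)(1-(2m+3)\omega)}\omega,\qquad e^{2y_2}R_2=4m+8-6\omega .
\]
At $\omega_*$, the $\varphi$-derivative of the first expression is $-8(m+1)$, and $R_2=1/(2z)$. This gives $\mu=\mu_m$.

The tensor $\kappa_0=\frac2n(n_2g_N|_1-n_1g_N|_2)$ is trace-free. It is divergence-free because it is invariant. The linearization of the Ricci endomorphism shows that $\Delta\kappa_0+2\Rm*\kappa_0=\mu\kappa_0$.

\begin{proposition}\label{prop_relax}
For large $r$, uniformly over all the solitons of a given case,
\begin{equation}\label{eq_relax}
1\leq\Phi'\leq1+\frac nr,\qquad0<y_i'\leq\frac nr,\qquad y_i'=\big(1+O(r^{-1})\big)R_i+O(e^{-r/2}).
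\end{equation}
\end{proposition}

\begin{proof}
By (F1), each $R_i$ is positive and $\log R_i$ has bounded partial derivatives in $y_1,y_2$. Since $(e^\Phi y_i')'=e^\Phi R_i$, we have $y_i'>0$. The first two bounds follow from \eqref{eq_ode} and (F2). Now write
\[
y_i'(r)=e^{\Phi(r/2)-\Phi(r)}y_i'(r/2)+\int_{r/2}^re^{\Phi(\tilde r)-\Phi(r)}R_i(\tilde r)\,d\tilde r .
\]
On $[r/2,r]$, both $\Phi'-1$ and $(\log R_i)'$ are $O(1/r)$. This gives the last bound.
\end{proof}

We take $z$ as the independent variable. Put $v=z'$ and $\psi=z\varphi'$. Then \eqref{eq_ode} becomes
\begin{equation}\label{eq_U}
\frac{dv}{dz}=U_1:=\frac{2\Sigma}{nv}-\Phi'+\frac vz,\qquad\frac{d\psi}{dz}=U_2:=\frac{\Theta-\Phi'\psi}v+\frac\psi z,\qquad z\frac{d\varphi}{dz}=\frac\psi v,
\end{equation}
where
\[
\Phi'^2=1+\frac\Sigma z+\frac{nv^2}{4z^2}+\frac{n_1n_2\psi^2}{nz^2}.
\]
At $(v,\psi,\varphi,1/z)=(1,0,0,0)$, the vector $U=(U_1,U_2)$ vanishes and its Jacobian in $(v,\psi)$ is $-I$. Near this point we may use $(U,\varphi)$ as the unknowns. The system becomes
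\begin{equation}\label{eq_fastslow}
\frac{dU}{dz}=\mathcal MU+\frac{\mathcal N}z,\qquad z\frac{d\varphi}{dz}=-\mu\varphi+O\Big(|\varphi|^2+\frac{|\varphi|}z+|U|\Big).
\end{equation}
The right sides are analytic in $(U,\varphi,1/z)$, with $\mathcal M(0)=-I$ and $\mathcal N(0)=0$.

Along each of our solitons, $\varphi\to0$ by (F1). By \eqref{eq_ode}, \eqref{eq_relax} and (F2), we have $cr\leq z\leq Cr^2$ for large $r$. Hence \eqref{eq_relax} gives $U\to0$.

\begin{proposition}\label{prop_c}
Assume $\frac12<\mu\leq1$. Let $\epsilon$ be small and $z_1\geq\epsilon^{-2}$. Every complex solution of \eqref{eq_fastslow} with $|\varphi(z_1)|\leq\epsilon$ and $|U(z_1)|\leq\epsilon^2$ exists for all $z\geq z_1$. The function $z^\mu\varphi$ converges, uniformly in these initial data, to a limit $\mathsf c$ with
\begin{equation}\label{eq_c}
|\mathsf c-z_1^\mu\varphi(z_1)|\leq C\epsilon^2z_1^\mu .
\end{equation}
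In particular, $\mathsf c$ is a holomorphic function of the initial data.
\end{proposition}

\begin{proof}
Put $b=z_1/z$. As long as $|\varphi|\leq2\epsilon b^{3\mu/4}$ and $|U|\leq2\epsilon^2b^{1+3\mu/4}$, we have
\[
\frac{d|U|}{dz}\leq-\frac12|U|+C\epsilon^3b^{1+3\mu/4},\qquad\Big|z\frac d{dz}(z^\mu\varphi)\Big|\leq C\epsilon^2z_1^\mu b^{\mu/2}.
\]
For small $\epsilon$, these inequalities prevent equality in either of the two bounds. So the bounds persist for all $z\geq z_1$. Integrating the second inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem_RAP}
Each soliton in Table \ref{tab_1} is RAP with exponent $\mu$ and $\kappa=\mathsf c\kappa_0$. Appleton's solitons are RAP with $\kappa=0$.
\end{lemma}

\begin{proof}
For $\mu>0$, Proposition \ref{prop_c} gives $\varphi=O(z^{-\mu})$. The first equation in \eqref{eq_fastslow} then gives $U=O(z^{-1-\mu})$.

For $\mu<0$, the second equation and $\varphi\to0$ give $|\varphi(z)|\leq C\sup_{[z,\infty)}|U|$. Using the two equations alternately, we get $U=O(z^{-1})$, $\varphi=O(z^{-1})$, $U=O(z^{-2})$ and $\varphi=O(z^{-2})$.

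In both cases, each $z$-derivative improves these bounds by a factor $z^{-1}$. Suppose that this holds up to order $i$. The second equation gives it for $\varphi^{(i+1)}$. Differentiating the first equation $i+1$ times gives
\[
\frac d{dz}U^{(i+1)}=(-I+o(1))U^{(i+1)}+O(z^{-i-1-\mu'}),
\]
where $\mu'=1+\mu$ if $\mu>0$ and $\mu'=2$ otherwise. This gives the bound for $U^{(i+1)}$.

For $\mu>0$, it follows that $\varphi=\mathsf cz^{-\mu}+O(z^{-2\mu})$, with all $z\partial_z$-derivatives. By \eqref{eq_U}, up to errors of the same kind,
\[
\Phi'=1+\frac n{4z},\qquad\frac1v=1+\frac{n-4}{4z},\qquad f'=\Phi'-\frac{nv}{2z}=1-\frac n{4z}.
\]
For $\mu<0$ the same formulas hold with $\mathsf c=0$ and errors $O(z^{-2})$. Since $e^\beta=1/v$ and $\xi=f'v$, we obtain \eqref{eq_RAP}.
\end{proof}

\section{Nondegenerate Ricci solitons}

Let $S$ be one of the solitons of Section \ref{sec_asymp}. Let
\[
h=h_0\,dr^2+h_1e^{2y_1}g_1+h_2e^{2y_2}g_2
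\]
be an invariant tensor in $L^2(e^fdV)$ with $L_Sh=0$. It decays as in Proposition \ref{prop_decay}.

\begin{proposition}\label{prop_gauge}
The pair $(g_S+\epsilon h,\ f-\frac\epsilon2\tr h)$ solves the normalized soliton equations to first order in $\epsilon$. If $h=\Lie_Yg_S$ on $\{r>0\}$ for a radial vector field $Y=Y(r)\partial_r$, then $h=0$.
\end{proposition}

\begin{proof}
Put $\Delta_f=\Delta+\nabla_{\nabla f}$ and $\varpi=\operatorname{div}h+h(\nabla f,\cdot)$. Every vector field $Y$ satisfies $L_S(\Lie_Yg_S)=\Lie_{\Delta_fY}g_S$; see \cite[Section 4]{Bre1}. The adjoint of this identity gives $\Delta_f\varpi=0$. Since $\varpi$ tends to $0$ at infinity, it vanishes by the maximum principle.

The first variation of $\Ric-\nabla^2f$ along our pair is $-\frac12L_Sh+\frac12\Lie_{\varpi^\sharp}g_S=0$. By the Bianchi identity, the first variation of $R+|\nabla f|^2$ is then constant. It decays, so it is zero.

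If $h=\Lie_Yg_S$, then $Y(r)=h_1/(2y_1')$. This is $O(r)$ near $r=0$ and $O(ze^{-3f/4})$ at infinity. Integration by parts gives $\int|h|^2e^f=-2\int\varpi(Y)e^f=0$.
\end{proof}

A dot will denote the first variation along this pair at a fixed point of $S$. Thus $\dot y_i=h_i/2$ and $\dot\Phi=-h_0/2$.

\subsection{One-parameter families}

Following \cite{DW,Chi}, put
\[
X_i=\frac{y_i'}{\Phi'},\qquad Y_1=\frac{e^{-y_1}}{\Phi'},\qquad Y_2=\frac{e^{y_1-2y_2}}{\Phi'},\qquad\Gamma=n_1X_1^2+n_2X_2^2 .
\]
The functions $\tilde R_i=R_i/\Phi'^2$ are quadratic polynomials in $Y_1,Y_2$, and \eqref{eq_ode} becomes
\begin{equation}\label{eq_XY}
\frac{dX_i}{d\Phi}=X_i(\Gamma-1)+\tilde R_i,\qquad\frac{dY_1}{d\Phi}=Y_1(\Gamma-X_1),\qquad\frac{dY_2}{d\Phi}=Y_2(\Gamma+X_1-2X_2).
\end{equation}
The normalization gives $\Phi'^{-2}=1-\Gamma-n_1\tilde R_1-n_2\tilde R_2$. Hence $(X,Y)$ determines $(y_1,y_2,y_1',y_2')$ analytically.

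Each family in Table \ref{tab_1} emanates from a hyperbolic critical point. If the singular orbit is a point, the critical point is $(\frac1n,\frac1n,\frac1n,\frac1n)$, with eigenvalues $\frac2n,\frac2n,\frac{1-n}n,-\frac{n+1}n$. Otherwise it is $(\frac1{n_1},0,\frac1{n_1},0)$, with eigenvalues $\frac2{n_1}$ and $\frac{1-n_1}{n_1}$, each of multiplicity two. The unstable eigenvalue is semisimple. By Poincar\'e's theorem, the flow on the two-dimensional unstable manifold is analytically linearizable.

The family corresponds to an open sector of rays in this manifold. We parametrize it analytically by $s\in(0,\infty)$; in the notation of \cite{Chi}, $s=s_1/s_4$. The boundary ray $s=0$ represents a Bryant soliton, times a flat factor in the second case. On it, $e^{2y_1-2y_2}=Y_2/Y_1$ is identically $1$ in the first case and $0$ in the second.

\begin{proposition}\label{prop_nonconstant}
The coefficient $\mathsf c(s)$ is real analytic on $(0,\infty)$, and $|\mathsf c(s)|\to\infty$ as $s\to0$. At fixed $z$, we have $\partial_s\varphi=(\mathsf c'(s)+o(1))z^{-\mu}$ as $z\to\infty$.
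\end{proposition}

\begin{proof}
Fix $s_0$ and a small $\epsilon$. For large $z_1$, the data $(U,\varphi)(z_1)$ satisfy the hypotheses of Proposition \ref{prop_c} strictly at $s_0$. They depend analytically on $s$ near $s_0$. Proposition \ref{prop_c} and Cauchy's estimate give the first and last claims.

Let $r_s$ be the first radius at which $|\varphi|=\epsilon$, and let $z_s=z(r_s)$. As $s\to0$, the trajectories converge to the one with $s=0$, uniformly on half-lines $(-\infty,\Phi_0]$. Hence $r_s\to\infty$, and $y_1(1)$ stays bounded.

At $r_s$, the functions $z$, $e^{2y_1}$ and $1/R_s$ are comparable. By \eqref{eq_ode} and the uniform bounds on $\Phi'$ and $y_1'$, we get $cr_s\leq z_s\leq Cr_s^{2n}$. So \eqref{eq_relax} gives $v-2\Sigma/n\to0$ and $\psi-\Theta\to0$ at $r_s$. Thus $U(z_s)\to0$. By \eqref{eq_c}, we conclude that $|\mathsf c(s)|\geq(\epsilon-C\epsilon^2)z_s^\mu\to\infty$.
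\end{proof}

\begin{lemma}\label{lem_family}
If $\mathsf c'(s)\neq0$, the soliton with parameter $s$ is $G$-nondegenerate.
\end{lemma}

\begin{proof}
Let $h$ be as above. By Proposition \ref{prop_gauge}, the variation of $(X,Y)$ at fixed $\Phi$ solves the variational equation of \eqref{eq_XY}. It is bounded as $\Phi\to-\infty$, because the $h_i$ and their derivatives are bounded near $r=0$ and $\Phi'\geq1$. By hyperbolicity, it is tangent to the unstable manifold. So it equals $b\,\partial_s(X,Y)$, for a constant $b$, plus a vector tangent to the trajectory.

The variation of $\varphi$ at fixed $z$ is therefore
\[
\dot\varphi-\dot z\,\frac{d\varphi}{dz}=b\,(\mathsf c'(s)+o(1))z^{-\mu}.
\]
The left side decays exponentially, so $b=0$. The variation of $(y_i,y_i')$ is then $Y(r)\,(y_i',y_i'')$ for some function $Y(r)$. This means that $h_i=2Yy_i'$ and $h_0=2Y'$. So $h=\Lie_{Y\partial_r}g_S$, and $h=0$ by Proposition \ref{prop_gauge}.
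\end{proof}

By Proposition \ref{prop_nonconstant}, the zeros of $\mathsf c'$ are discrete. Each manifold $M$ in Table \ref{tab_1} is the $G$-manifold obtained from $S$ by adding a point or a sphere $\mathbb S^{n_1}$. Theorem \ref{thm_2} now follows from Theorem \ref{thm_1} and Lemmas \ref{lem_RAP} and \ref{lem_family}.

\subsection{Ricci solitons on line bundles}

Uniqueness of Appleton's solitons within their ansatz is proved by a monotonicity argument in \cite{DeW}, and uniqueness and stability are studied in \cite{Law}. We need an infinitesimal form of uniqueness, and we include a short proof.

\begin{lemma}\label{lem_appleton}
Appleton's solitons over $\mathbb{CP}^m$ are $G$-nondegenerate.
\end{lemma}

\begin{proof}
Put $\omega=e^{2\varphi}\leq1$, $\Upsilon=\Phi-y_2$ and $d\varsigma=e^{-\Phi}dr$. Then \eqref{eq_ode} gives
\begin{equation}\label{eq_toda}
\begin{split}
\varphi_{\varsigma\varsigma}&=-(2m+2)(1-\omega)e^{2\Upsilon},\\
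\Upsilon_{\varsigma\varsigma}&=\big((2m-1)(2m+2)-(2m-2)\omega\big)e^{2\Upsilon}+e^{2\Phi},\\
\Phi_{\varsigma\varsigma}&=2m(2m+2-\omega)e^{2\Upsilon}+e^{2\Phi}.
\end{split}
\end{equation}
The function $\varphi\leq0$ is concave in $\varsigma$ and tends to $0$, so $\varphi'\geq0$. As $r\to0$ we have $\varsigma\to-\infty$, and $\varphi_\varsigma,\Upsilon_\varsigma,\Phi_\varsigma$ tend to a common limit $b>0$.

Let $h$ be as above. Smoothness gives $h_0(0)=h_1(0)$. We may assume $h_2(0)\geq0$. Add the constant $h_0(0)$ to $\dot f$, so that $\dot\Phi=h_0(0)-h_0/2$. The form $d\varsigma$ then varies by $(h_0-h_0(0))d\varsigma$. Define $\zeta$ by
\[
\zeta_\varsigma=h_0-h_0(0),\qquad\zeta(-\infty)=\frac{h_0(0)-h_2(0)}{2b}.
\]
The variations $\delta F=\dot F-\zeta F_\varsigma$ at fixed $\varsigma$ solve the linearization of \eqref{eq_toda}. The vector $\mathbf w=(-\delta\varphi,\delta\Upsilon,\delta\Phi)$ tends to $\mathbf w_0=(0,0,h_2(0)/2)$ as $\varsigma\to-\infty$.

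By inspection of \eqref{eq_toda}, $\mathbf w_{\varsigma\varsigma}=\mathbf M\mathbf w$, where $\mathbf M$ has nonnegative entries that decay exponentially at $-\infty$. Hence
\[
\mathbf w(\varsigma)=\mathbf w_0+\int_{-\infty}^\varsigma(\varsigma-\tilde\varsigma)\,\mathbf M\mathbf w\,d\tilde\varsigma .
\]
If $h_2(0)=0$, then $\mathbf w=0$. So $h=\Lie_{\zeta\partial_\varsigma}g_S$, and $h=0$ by Proposition \ref{prop_gauge}.

Suppose $h_2(0)>0$. The entry $\mathbf M_{23}$ is positive, and $\mathbf M_{12}$ is positive near $-\infty$. Picard iteration shows that all components of $\mathbf w$ are positive and nondecreasing. For large $r$ we obtain
\[
\dot\varphi-\frac{\varphi'}{\Phi'}\dot\Phi=\delta\varphi-\frac{\varphi'}{\Phi'}\delta\Phi\leq\delta\varphi\leq-c<0 .
\]
The left side tends to $0$, which is a contradiction.
\end{proof}

The $G$-action extends to $\mathbb P(\mathcal O\oplus\mathcal O(-e))$. Theorem \ref{thm_3} follows from Theorem \ref{thm_1} and Lemmas \ref{lem_RAP} and \ref{lem_appleton}.

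\section{Solitons with positive sectional curvatures}

In this section the group $G$ is trivial. We use the Ricci tensor as a barrier, following Brendle \cite{Bre2}.

\begin{lemma}\label{lem_positive}
A RAP steady soliton with positive sectional curvature is nondegenerate for the trivial group.
\end{lemma}

\begin{proof}
Compute $\Ric=\frac12\Lie_{\xi\partial_z}g_S$ from \eqref{eq_RAP}. In an orthonormal frame, its radial entry is $(\frac n4+o(1))z^{-2}$, its tangential block is $(\frac12+o(1))z^{-1}I$, and its mixed entries are $O(z^{-3/2-\delta})$. Thus $\Ric\geq cz^{-2}g_S$.

Let $h\in L^2(e^fdV)$ satisfy $L_Sh=0$. By Proposition \ref{prop_decay}, there is a least $b\geq0$ with $-b\Ric\leq h\leq b\Ric$. Suppose $b>0$. After changing the sign of $h$ if necessary, the tensor $T=b\Ric-h\geq0$ has a null vector at some point. It is positive definite outside a compact set.

Since $L_S\Ric=0$ and the sectional curvature is positive, we have $\Delta_fT=-2\Rm*T\leq0$. The least eigenvalue of $T$ is therefore $\Delta_f$-superharmonic in the barrier sense. By the strong maximum principle it vanishes identically, which is a contradiction. Hence $h=0$.
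\end{proof}

A complete noncompact manifold of positive sectional curvature is diffeomorphic to Euclidean space \cite{GM}. It thus embeds as an open ball in every manifold of the same dimension. Theorem \ref{thm_1} and Lemma \ref{lem_positive} give the first statement of Theorem \ref{thm_4}.

By \cite[Theorem 1.8]{Chi}, the solitons on $\mathbb H^{m+1}$ and $\mathbb O^2$ with small $s>0$ have positive sectional curvature. By Lemma \ref{lem_RAP}, they are RAP with rational exponent. An isometry between two of these normalized solitons preserves $\nabla f$, since $\nabla R=-2\Ric(\nabla f)$ and $\Ric>0$. It then preserves the volume and the trace-free Ricci tensor of each level set of $f$, and hence it preserves $|\mathsf c|$. By Proposition \ref{prop_nonconstant}, $|\mathsf c|$ takes a continuum of values on every interval $(0,s_0)$. This completes the proof of Theorem \ref{thm_4}.

\end{document}
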